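\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\bA}{\overline{\mathbb{A}}}
\newcommand{\bF}{\overline{F}}
\newcommand{\bC}{\overline{C}}
\newcommand{\bS}{\overline{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bO}{\overline{\mathcal{O}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bE}{\overline{\mathcal{E}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
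\newcommand{\g}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\epsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PGSp}{\mathrm{PGSp}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Bun}{Bun}

\title[Hecke-finite functions for nilpotent extensions of curves]{Hecke-finite automorphic functions for nilpotent extensions of curves over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Braverman and Kazhdan conjectured that the unramified Hecke-finite functions for a split semisimple group $G$ on a nilpotent extension of a curve over a finite field form a finite-dimensional space. For square-zero extensions this was known for $\mathrm{PGL}_2$ and $\mathrm{PGL}_3$. Away from small characteristics, we prove it for extensions of any length, and at any level, whenever the simple factors of $G$ are of type $A$ or $C$. In genus at least two these are exactly the groups for which it holds. For $\mathrm{PGL}_n$ we find the optimal Harder--Narasimhan bound on the support, which is linear in $n$. We also prove that Hecke-finite functions are cuspidal for every $G$ and in every characteristic.
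\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $\bC$ be a smooth projective geometrically connected curve of genus $g$ over a finite field $k$ of characteristic $p$, and let $G$ be a split semisimple group over $\mathbb{Z}$. The cusp forms on $\Bun_G(\bC)$ span a finite-dimensional space \cite{Ha}. They are exactly the finitely supported functions that generate a finite-dimensional Hecke module \cite{Laf}.

In the analytic Langlands program one replaces $\bC$ by a curve over a non-archimedean local field. If that curve has good reduction, automorphic functions on it can be built from automorphic functions on the infinitesimal neighbourhoods of the special fiber \cite{BK,BKPW}. One would therefore like to know which of the classical finiteness theorems survive on a nilpotent extension of $\bC$.

\subsection{Main conjectures and results}
Let $C$ be a special nilpotent extension of $\bC$ of length $N\geq2$ (see Section \ref{setup}). The square-zero case is $N=2$. Let $F$ be the generic stalk of $\cO_C$, and let $\cO\subset\A$ be the integral adeles and the adeles. We write $\cS(\cdot)$ for locally constant functions with compact support.

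For a compact open subgroup $K\subset G(\A)$, a function $f\in\cS(G(F)\backslash G(\A))^K$ is \emph{Hecke-finite} if it generates a finite-dimensional module over the Hecke algebra $\mathcal{H}_K$. It is \emph{finitary} if it generates an admissible representation of $G(\A)$. It is \emph{cuspidal} if $\int_{U(F)\backslash U(\A)}f(ux)\,du=0$ for all $x$ and the unipotent radical $U$ of every proper standard parabolic subgroup. \emph{Unramified} means that $K=G(\cO)$.

\subsubsection{The conjectures}
We use the formulation of \cite{W}.

\begin{conj}[\cite{BK,BKP}]\label{conj}
\begin{enumerate}
\item Cuspidality and Hecke-finiteness are equivalent for unramified functions.
\item The unramified Hecke-finite functions form a finite-dimensional space.
\end{enumerate}
\end{conj}

Wong \cite{W} proposed a quantitative form of (2). Let $\mathfrak{U}_m\subset\Bun_G(\bC)$ consist of the bundles whose Harder--Narasimhan coweight is at most $m(2g-2)$ on the highest root of every simple factor. For $\PGL_n$ this says $\mu_{\max}-\mu_{\min}\leq m(2g-2)$. Let $r:\Bun_G(C)\to\Bun_G(\bC)$ be the reduction map, and let $S_h$ be the union of the supports of the unramified Hecke-finite functions. Wong asks for the least $m=b_h(C,G)$ with $S_h\subset r^{-1}(\mathfrak{U}_m)$. He conjectures that it is finite, and that in type $A$ it grows at most quadratically with the rank. He suggests that the growth may be linear.

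For $N=2$, Conjecture \ref{conj} was proved for $\PGL_2$ by Braverman, Kazhdan and Polishchuk \cite{BKP}; see also the local results of \cite{KY}. The main theorem of \cite{W} treats $\PGL_3$ with $N=2$ and $p>3$. It says that (2) holds, that unramified Hecke-finite functions are cuspidal, and that $S_h\subset r^{-1}(\mathfrak{U}_3)$.

\subsubsection{Main results}
Let $c_G$ be the largest Coxeter number of a simple factor of $G$. We index symplectic groups by the size of the matrices, so that $c_G=n$ for both $\PGL_n$ and $\Sp_n$.

\begin{thm}\label{main}
Let $G$ be split semisimple and let $C$ have length $N\geq2$.
\begin{enumerate}
\item Every Hecke-finite function, of any level, is cuspidal.
\item Suppose that all simple factors of $G$ are of type $A$ or $C$, and that $p>(N-1)c_G$. Then for every $K$ the Hecke-finite functions of level $K$ form a finite-dimensional space, and they are all finitary. In particular Conjecture \ref{conj}(2) holds.
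\item If moreover all simple factors are of type $A$, then $S_h\subset r^{-1}(\mathfrak{U}_{c_G-1})$. For $g\geq2$ and $p>(N-1)n$ we have
\[ b_h(C,\PGL_n)=n-1. \]
\item Suppose that $g\geq2$, that $p>\dim G$, and that some simple factor of $G$ is not of type $A$ or $C$. Then $b_h(C,G)=\infty$, and the unramified Hecke-finite functions form an infinite-dimensional space.
\end{enumerate}
\end{thm}

Here $B_2=C_2$ and $D_3=A_3$. Thus, for $g\geq2$ and large $p$, Conjecture \ref{conj}(2) holds if and only if all simple factors are of type $A$ or $C$. For $\PGL_n$ and $N=2$ the hypothesis on the characteristic is $p>n$, so Theorem \ref{main} contains the main theorem of \cite{W}.

\begin{rems}
\begin{enumerate}
\item We do not determine $b_h$ in type $C$, and we do not treat the implication from cuspidal to Hecke-finite.
\item We obtain $b_h(C,\PGL_3)=2$, whereas a remark in \cite[\S1.5]{W} asserts that the value is $3$. For $n=3$, the three regularity conditions in the proof of \cite[Proposition 6.3]{W} bound the three cyclic differences of degrees by $2g-2$. Used together, they also give $2$.
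\item By Theorem \ref{structure}, a nilpotent orbit of $\mathfrak{pgl}_n$ carries Hecke-finite functions only if the sizes of its Jordan blocks differ by at most one. For $n\geq4$ this disagrees with \cite[Proposition 6.3]{W} on the subregular orbit. The argument there examines only diagonal representatives of double cosets.
\end{enumerate}
\end{rems}

\subsection{Summary of the argument}
We iterate the orbit decomposition of \cite{BKP,W} until only a reductive group and a Heisenberg group remain. This follows the pattern of Duflo's Mackey theory \cite{Du}, with stabilizers described by subalgebras as in \cite{Bo}. It attaches a matrix $X\in M_n(F)$ to each point in the support of $f$.

If $f$ is Hecke-finite, $X$ admits no proper degeneration of a certain kind. On the other hand, the centralizer of a lift of $X$ acts on an affine Springer fiber, and moving to a fixed point is such a degeneration. In types $A$ and $C$ the fixed points are modules over a maximal order. So $X$ resembles the elements used by Howe \cite{Ho} to construct tame supercuspidal representations. The approximate roots of Abhyankar and Moh \cite{AM} then give maps between subquotients of the reduced bundle, and these maps bound its slopes.

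The lower bounds come from Poincar\'e series modelled on the simple supercuspidal and epipelagic representations of \cite{GR,RY}.

\subsection{Organization of the paper}
Section \ref{basic} fixes notation. Section \ref{orbit} carries out the iterated decomposition and proves the vanishing of constant terms. Section \ref{closed} determines the shape of $X$, and Section \ref{bounds} derives the support bounds. Section \ref{examples} constructs Hecke-finite functions. Section \ref{proof} assembles the proof of Theorem \ref{main}.

\section{Automorphic functions for nilpotent extensions}\label{basic}

\subsection{Nilpotent extensions}\label{setup}
Let $C$ be a scheme with $C_{\mathrm{red}}=\bC$ and nilradical $\cN$. We assume that $\cL=\cN/\cN^2$ is a line bundle of degree zero, that $\cN^i/\cN^{i+1}\simeq\cL^i$ for $i<N$, and that $\cN^N=0$. We also assume that $C$ is either a $k$-scheme or smooth over $\mathfrak{o}/\fm^N$, where $(\mathfrak{o},\fm)$ is the ring of integers of a local field with residue field $k$. The last assumption is automatic for $N=2$, since $p$ is then a section of $\cL$ and so is zero or nowhere vanishing.

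A bar denotes reduction modulo nilpotents. For a closed point $v$, let $\cO_v\subset F_v$ be the completed local ring and its total ring of fractions, and put $K_v=G(\cO_v)$. We choose the following lifts:
\begin{itemize}
\item a complete discrete valuation ring $\tilde F$ with uniformizer $\eps$ and $\tilde F/\eps^N=F$;
\item complete two-dimensional regular local rings $\tilde\cO_v$ with parameters $\eps_v,z$ and $\tilde\cO_v/\eps_v^N=\cO_v$;
\item maps $\tilde F\to\tilde F_v$ lifting $F\to F_v$, where $\tilde F_v$ is the $\eps_v$-adic completion of $\tilde\cO_v[1/z]$.
\end{itemize}
They exist by formal smoothness over $k$ or $\mathfrak{o}$. Put $L=\tilde F[1/\eps]$ and $L_v=\tilde F_v[1/\eps]$, with the valuation $\val(\eps)=1$. The valuation of $\bF_v$ is $\ord_v$, and $\deg a=\sum_v\ord_v(\bar a)\deg v$ for an idele $a$. For an $F$-module $M$ we write $M_R=M\otimes_FR$ and $M_v=M_{F_v}$.

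\subsection{Duality}
Fix a character $\psi$ of $\A/F$ which is nontrivial on $\eps^{N-1}\A$. Filtering by powers of $\eps$ and using duality for $\bA$, one sees that $\psi(ab)$ makes $\A$ and each $F_v$ self-dual. Likewise, for a finitely generated $F$-module $M$, the characters of $M_\A/M$ are the $\psi\circ l$ with $l\in\Hom_F(M,F)$. The rings $\cO_v$ are Gorenstein, so the annihilator of $\cO$ is $\delta_0^{-1}\cO$ for an idele $\delta_0$. Intersecting with $\eps^{N-1}\A$ and using $\deg\cL=0$ gives $\deg\delta_0=2g-2$.

\subsection{Weakly Hecke-finite functions}
Call a vector in a smooth representation of $G(\A)$ \emph{weakly Hecke-finite} if, for almost all $v$, its $G(F_v)$-span has finite-dimensional $K_v$-invariants. Hecke-finite functions have this property. Weakly Hecke-finite vectors form a subrepresentation, and they are preserved by $G(\A)$-equivariant maps.

\section{An iterated orbit decomposition}\label{orbit}

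In Sections \ref{orbit}--\ref{bounds} we fix the projection $\pi:G\to H$ onto a simple factor of $G^{\mathrm{ad}}$. We assume that $H=\PGL_n$ (type $A$) or $H=\PGSp_n$ (type $C$), and that $p>(N-1)n$. The simply connected cover $H^{\mathrm{sc}}$ maps to $G$.

In type $C$, let $*$ be the adjoint involution of $M_n$. All algebras and ideals in a datum or refinement below are then required to be $*$-stable, the matrices $X,X'$ are required to be skew, and $M^-$ denotes the skew part of $M$. In type $A$ we put $M^-=M$. Orthogonal complements are taken in $M_n$ for the trace form.

\subsection{Data and refinements}
For a nilpotent $F$-subalgebra $I\subset M_n(F)$ and $R=F,F_v,\A$, put $U_I(R)=1+I_R$ in type $A$ and $U_I(R)=(1+I_R)\cap\Sp_n(R)$ in type $C$. This group maps to $H^{\mathrm{sc}}(R)$, hence to $G(R)$, by $u\mapsto\det(u)^{-1/n}u$. The series $\log$ and $\exp$ are truncated below degree $p$. For $X\in M_n(F)$ put
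\[ \psi_X(u)=\psi(\tr(X\log u)),\qquad \beta(a,b)=\tr(X[a,b]). \]
We have the identity
\begin{equation}\label{cyc}
\beta(ab,c)=\beta(a,bc)+\beta(b,ca).
\end{equation}

\begin{defn}
A \emph{datum} $(A,I,X)$ consists of a unital $F$-subalgebra $A\subset M_n(F)$, a nilpotent ideal $I\subset A$, and $X\in A$ with $\beta(A,I)=0$. We write $J$ for the radical of $A$, and $B(R)\subset G(R)$ for the preimage under $\pi$ of $A_R^\times/R^\times$. We put $\cX_R=X+I_R^\perp$.
\end{defn}

In a basis adapted to a composition series of the $A$-module $\bF^n$, the elements of $J$ are strictly upper triangular modulo $\eps$. A product of more than $(N-1)n$ such matrices has zero diagonal, so $\tr(XJ^p)=0$. By the Campbell--Hausdorff formula, $\psi_X$ is therefore a $B(\A)$-invariant character of $U_I(\A)$. It is trivial on $U_I(F)$.

Suppose that $I'\supset I$ is nilpotent, that $I'^2\subset I$, and that $\psi_X$ is a character of $U_{I'}(\A)$. The map $u\mapsto u-1$ identifies $U_{I'}/U_I$ with $(I'/I)^-$. So a smooth function $\phi$ on $U_{I'}(F)\backslash G(\A)$ which transforms by $\psi_X$ under $U_I(\A)$ has a Fourier expansion
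\begin{equation}\label{fourier}
\phi=\sum_{X'}\phi_{X'},\qquad \phi_{X'}(x)=\int_{U_{I'}(F)\backslash U_{I'}(\A)}\phi(ux)\psi_{X'}(u)^{-1}du,
\end{equation}
where $X'$ runs over $X+(I^\perp)^-$ modulo $I'^\perp$.

To \emph{refine} a datum, choose an ideal $I'$ with
\[ I\subsetneq I'\subset J,\qquad JI'+I'J\subset I,\qquad \beta(I',I')=0, \]
choose $X'\in X+I^\perp$, and put $A'=\{a\in A:\tr(X'[a,I'])=0\}$. By \eqref{cyc} this is a subalgebra, and it contains $I'$. A triple is \emph{reachable} if it is obtained from $(M_n(F),0,0)$ by successive refinements. Part (1) of the next lemma shows that $X'\in A'$ at each step, so reachable triples are data. A reachable datum with no refinement is \emph{terminal}.

\begin{lem}\label{inter}
Let $(A,I,X)$ be reachable, let $R=F$ or $F_v$, and let $Y,Y'\in\cX_R$.
\begin{enumerate}
\item If $a\in M_n(R)$ and $aY=Y'a$, then $a\in A_R$.
\item If $Y-Y'\in A_R^\perp$, then $Y$ and $Y'$ are conjugate under $1+I_R$.
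\end{enumerate}
\end{lem}
\begin{proof}
Assume both statements for $(A,I,X)$, and let $Y,Y'\in X'+I_R'^\perp$ for a refinement. In (1) we know that $a\in A_R$. For $y\in I'$ we get $\tr(X'[a,y])=\tr(Y'ay)-\tr(Yya)=0$, so $a\in A'_R$.

For (2), let $u=1+y$ with $y\in I'_R$. For $a\in A_R$,
\[ \tr((uYu^{-1}-Y)a)=\tr(Y[u^{-1}a,y])=\tr(X'[a,y]). \]
The pairing $A/A'\times I'\to F$ has no left kernel, and $F$ is self-injective. So every functional on $A_R/A'_R$ arises from some $y$. We can thus arrange that $uYu^{-1}-Y'\in A_R^\perp$, and conclude by induction.
\end{proof}

\subsection{Terminal data}
Let $(A,I,X)$ be terminal. Then $J^2\subset I$. Otherwise, for the largest $m$ with $J^m\not\subset I$, the ideal $I+J^m$ would give a refinement by \eqref{cyc}. The kernel of $\beta$ on $J$ is an ideal, again by \eqref{cyc}, so it equals $I$. Hence $\eps\in I$, and $\beta$ is a nondegenerate alternating form on the $\bF$-vector space $J/I$.

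The algebra $\bS=A/J$ has a faithful module of dimension $n<p$, so it is separable over $\bF$. By \cite{Az} it lifts to a separable $F$-subalgebra $S\subset A$, unique up to conjugation by $1+J$. In type $C$ we may take $S$ to be $*$-stable, because $1+J$ is nilpotent of odd exponent. Let $\sum s_i\otimes s_i'$ be a separability idempotent. Then $\sum s_iXs_i'$ commutes with $S$, and it is congruent to $X$ modulo $I^\perp$ since $\beta(A,I)=0$. Taking its skew part in type $C$, \emph{we assume from now on that $X$ commutes with $S$.}

\begin{lem}\label{slice}
Let $Y\in\cX_{F_v}$, and choose $y\in J_v$ with $\tr((Y-X)a)=\beta(a,y)$ for all $a\in J_v$. There is a unique $\xi\in\bS_v$ with
\begin{equation}\label{xi}
\eps^{N-1}\tr(\xi a)=\tr\bigl(Y(1+y)a(1+y)^{-1}\bigr)-\tr(Xa)\qquad(a\in A_v),
\end{equation}
and $Y$ is conjugate to $X+\eps^{N-1}\xi$ under $1+J_v$. The $A_v^\times$-orbit of $X$ is closed.
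\end{lem}
\begin{proof}
For $a\in J_v$ the right side of \eqref{xi} is $\tr((Y-X)a)+\beta(y,a)=0$. The trace form of $\bF^n$ is nondegenerate on $\bS$, since $n<p$. This gives $\xi$, and Lemma \ref{inter}(2) gives the conjugacy. The element $\xi$ is independent of the choice of $y$ and continuous in $Y$. If $Y=(1+y')X(1+y')^{-1}$ with $y'\in J_v$, we may take $y=y'$, so $\xi=0$. Since $A_v^\times=(1+J_v)S_v^\times$, the orbit of $X$ is the locus $\xi=0$.
\end{proof}

\begin{prop}\label{mackey}
Let $f\in\cS(G(F)\backslash G(\A))$ be weakly Hecke-finite, with $f(x)\neq0$. There are a terminal datum and a weakly Hecke-finite $\phi\in\cS(B(F)\backslash G(\A))$ with the following properties.
\begin{enumerate}
\item We have $\phi(x)\neq0$. The function $\phi$ transforms on the left by $\psi_X$ under $U_I(\A)$, and it is fixed on the right by the stabilizer of $f$.
\item For every $v$, the $G(F_v)$-span $V$ of $\phi$ is stable under multiplication by locally constant functions on $B(F_v)\backslash G(F_v)$.
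\end{enumerate}
\end{prop}
\begin{proof}
Start with $\phi=f$ and refine as long as possible. At each step replace $\phi$ by a coefficient $\phi'=\phi_{X'}$ of \eqref{fourier} with $\phi'(x)\neq0$. The process stops because $I$ grows. The map $\phi\mapsto\phi'$ is $G(\A)$-equivariant, and the stabilizer of $\psi_{X'}$ in $B$ is the group $B'$ attached to $A'$.

The support of $\phi'$ lies in $B(F)\Theta$ for a compact set $\Theta$. Only finitely many coefficients of $\phi$ are nonzero somewhere on $\Theta$, and $\phi'(b\,\cdot)=\phi_{b^{-1}X'b}$ for $b\in B(F)$. So $\phi'$ has compact support modulo $B'(F)$.

Assume (2) for $\phi$, and let $V'$ be the $G(F_v)$-span of $\phi'$. It is stable under multiplication by functions on $B(F_v)\backslash G(F_v)$, because this multiplication commutes with taking the coefficient. Restrict $V'$ to $G(\A^v)B(F_v)$, where $\A^v$ denotes the adeles away from $v$. There, right translation by $u\in U_{I'}(F_v)$ is multiplication by $b\mapsto\psi_{X'}(bub^{-1})$. These functions are closed under products and separate the points of $B'(F_v)\backslash B(F_v)$. On a compact subset they therefore span all locally constant functions.

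It follows that if $\varphi\in V'$ and $\chi$ is locally constant on $B'(F_v)\backslash G(F_v)$, then $\chi\varphi$ agrees with an element of $V'$ over any given point of $B(F_v)\backslash G(F_v)$. By smoothness they agree over a neighbourhood of that point. A partition of unity gives $\chi\varphi\in V'$.
\end{proof}

Let $V_B$ be the $B(F_v)$-module of restrictions of elements of $V$ to $G(\A^v)B(F_v)$. Property (2) says that $V$ is compactly induced from $V_B$. Hence
\begin{equation}\label{ind}
V^{K_v}\simeq\bigoplus_{h\in B(F_v)\backslash G(F_v)/K_v}V_B^{B_h},\qquad B_h=B(F_v)\cap hK_vh^{-1}.
\end{equation}
This space is finite-dimensional for almost all $v$.

\subsection{Constant terms}
A \emph{splitting idempotent} is an idempotent $\Pi\in S$ other than $0$ and $1$, with $\Pi\Pi^*=\Pi^*\Pi=0$ in type $C$. Put $\Pi F^n$ in degree $1$, put $\Pi^*F^n$ in degree $-1$ in type $C$, and put the remaining summand in degree $0$. This grades $A,J,I,S$, and $X$ has degree $0$. A positive multiple of the grading of $M_n$ comes from a cocharacter $\lambda$ of $H^{\mathrm{sc}}$.

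\begin{prop}\label{CT}
Suppose that we are in one of the following situations.
\begin{enumerate}
\item[(a)] $G$ and $p$ are arbitrary, $B=G$, $\phi\in\cS(G(F)\backslash G(\A))$ is weakly Hecke-finite, and $\lambda$ is a nontrivial cocharacter of $G$.
\item[(b)] $B$ and $\phi$ are as in Proposition \ref{mackey}, and $\lambda$ comes from a splitting idempotent.
\end{enumerate}
Let $MU$ be the parabolic subgroup of $G$ defined by $\lambda$, and put $B^+=B\cap U$. Then $\phi_U(y)=\int_{B^+(F)\backslash B^+(\A)}\phi(uy)\,du$ vanishes identically.
\end{prop}
\begin{proof}
Let $e_0\in\bigwedge^{\dim U}\g(\bF)$ span the top exterior power of $\operatorname{Lie}U$. It has $\lambda$-weight $d>0$, and it spans the only weight space of weight at least $d$. Define $\hgt(y)=\|\bar y^{-1}e_0\|$ using the adelic norm. This function is left $U(\A)$-invariant and takes values in $|k|^{\mathbb{Z}}$. It is bounded away from $0$ on $G(F)\Theta$ for compact $\Theta$, because nonzero rational vectors have norm at least $1$.

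Suppose $\phi_U\neq0$, and choose $y_0$ of minimal height with $\phi_U(y_0)\neq0$. Choose $v$ such that $K_v$ fixes $\phi$, $y_{0,v}\in K_v$, $\lambda$ is defined over $\cO_v$, $e_0$ is primitive at $v$, and $V^{K_v}$ is finite-dimensional. We may assume $y_{0,v}=1$. Put $a=\lambda(z^{-m})$ with $m>0$, and let $c\in B_1=B(F_v)\cap K_v$. Then
\[ \hgt(y_0aca^{-1})=\hgt(y_0)\,|z|^{md}\,\|\bar a\bar c^{-1}e_0\|_v. \]
If the $e_0$-coordinate of $\bar c^{-1}e_0$ is not a unit, this is less than $\hgt(y_0)$, so $\phi_U(y_0aca^{-1})=0$.

If that coordinate is a unit, the Bruhat decomposition over the residue field shows that $c\in U(\cO_v)M(\cO_v)U^-(\cO_v)$. The three factors lie in $B$. In case (b) this holds because the factors of a block Gauss decomposition of an element of $A_v$, with respect to idempotents of $A_v$, lie in $A_v$. Thus $aca^{-1}\in B^+(F_v)K_v$, and $\phi_U(y_0aca^{-1})=\phi_U(y_0)$.

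Consequently the function $y\mapsto\int_{B_1}\phi(yca^{-1})\,dc$ on $G(\A^v)B(F_v)$ has nonzero constant term at $y_0a$. These functions lie in $V_B^{B_1}$, which is finite-dimensional by \eqref{ind}. So the height is bounded away from $0$ on their supports, uniformly in $m$. But $\hgt(y_0a)=\hgt(y_0)|z|^{md}$ tends to $0$.
\end{proof}

\subsection{Local Higgs fields}
Keep $f,x,\phi$ as in Proposition \ref{mackey}. Suppose that $f$ is fixed by the principal congruence subgroup of level $\nu\in\cO\cap\A^\times$, and put
\[ \delta=\nu\delta_0,\qquad \kappa=\deg\delta=2g-2+\deg\nu. \]
Lift $\pi(x)$ to $\GL_n(\A)$ or $\mathrm{GSp}_n(\A)$. The lattices $\cE_v=x_v\cO_v^n$ define a vector bundle on $C$, with reduction $\bE$. Call a family of elements $\xi_v\in\bS_v$ \emph{adapted} if, for every $v$, some $(1+J_v)$-conjugate $Y_v$ of $X+\eps^{N-1}\xi_v$ satisfies $\delta_vY_v\cE_v\subset\cE_v$.

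\begin{prop}\label{higgs}
Adapted families exist. Moreover, for the grading defined by any splitting idempotent, there are $l\in\{1,2\}$, a nonzero $\xi\in(\bS_{-l})^-$, and an adapted family with $\xi_v\in\xi+\bS_{v,>-l}$ for all $v$. In particular, $\bS$ is simple in type $A$, and its simple factors are $*$-stable in type $C$.
\end{prop}
\begin{proof}
Since $\phi(x)\neq0$, the character $\psi_X$ is trivial on $U_I(F_v)\cap(1+\nu_v\End\cE_v)$. Apply this to $\exp(y/2)\exp(-y/2)^{-1}$ for $y\in(I_v\cap\nu_v\End\cE_v)^-$. We get $\psi(\tr Xy)=1$. In type $C$ this also holds for symmetric $y$, because $X$ is skew. By duality $X\in I_v^\perp+\delta_v^{-1}\End\cE_v$. Lemma \ref{slice} now gives an adapted family.

Given a splitting idempotent, put $I_{[l]}=I+J_{>0}+A_{\geq l}$ for $l=1,2,3$. Then $(I+A_{\geq0},I_{[l]},X)$ is a datum. Let $\phi_l$ be the $\psi_X$-coefficient of $\phi$ along $U_{I_{[l]}}$. We have $I_{[3]}\subset J$, and $\beta$ is nondegenerate on $J/I$. So $U_J(F)$ permutes transitively the characters occurring in \eqref{fourier} for $I'=I_{[3]}$. Replacing $x$ by a left $U_J(F)$-translate, which does not change the adapted families, we may assume $\phi_3(x)\neq0$.

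By Proposition \ref{CT}, $\phi_1=0$. Choose $l$ with $\phi_{l+1}(x)\neq0=\phi_l(x)$, and expand $\phi_{l+1}$ along $I_{[l]}/I_{[l+1]}=\bS_l$. The coefficient for some $X'=X+\eps^{N-1}\xi$, with $0\neq\xi\in(\bS_{-l})^-$, is nonzero at $x$. As in the first paragraph, there are $Y_v\in X'+I_{[l],v}^\perp$ with $\delta_vY_v\cE_v\subset\cE_v$.

Since $Y_v-X$ annihilates $J_{>0}$, we may take $y$ in degrees $\geq0$ in Lemma \ref{slice}. For $a\in A_{\geq l}$, the element $(1+y)a(1+y)^{-1}$ lies in $A_{v,\geq l}$ and is congruent to $a$ modulo $J_v$. So \eqref{xi} gives $\xi_v\in\xi+\bS_{v,>-l}$.

Finally, a central splitting idempotent would have $\bS_{-l}=0$. So none exists, which is the last assertion.
\end{proof}

\section{The orbits that carry Hecke-finite functions}\label{closed}

\subsection{Degeneration to a maximal order}
Below, $F'$ denotes a finite \'etale local $F$-algebra. It embeds in $F_v$ for infinitely many $v$.

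\begin{lem}\label{degen}
Let $e\leq n$, and let $X_1\in\mathfrak{gl}_e(F')$, respectively $X_1\in\mathfrak{sp}_e(F')$. After enlarging $F'$, there is $Y_1\in M_e(F')$ with the following properties.
\begin{enumerate}
\item For every embedding $F'\to F_v$, the matrix $Y_1$ lies in the closure of the orbit of $X_1$ under $\SL_e(F_v)$, respectively $\Sp_e(F_v)$.
\item $Y_1$ is the matrix of multiplication by an element of $O_E$ on $O_E/\eps^N$. Here $O_E$ is a product of totally ramified extensions of the unramified extension $D$ of $\tilde F$ with $D/\eps^N=F'$.
\end{enumerate}
\end{lem}
\begin{proof}
Lift $X_1$ to $\gamma_1\in M_e(D)$ with distinct eigenvalues, skew in the symplectic case. Put $E=D[1/\eps][\gamma_1]$, and enlarge $D$ so that the factors of $E$ are totally ramified. We modify the lattice $\Lambda=D^e$ until it is an $O_E$-module, keeping it self-dual in the symplectic case.

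\emph{One modification.} Put $R=D[s]_{(\eps,s)}$ and $D(s)=D[s]_{(\eps)}$. Let $y\in(O_E\otimes D(s))^\times$, with $yy^*=1$ in the symplectic case. The $R$-module
\[ y(\Lambda\otimes D(s))\cap(\Lambda\otimes R[1/\eps]) \]
is reflexive, hence free. In a basis of $\Lambda$, write it as $c(\Lambda\otimes R)$ with $c$ in $\GL_e(R[1/\eps])$, respectively $\Sp_e(R[1/\eps])$. Put $\Lambda'=c(0)\Lambda$. Every element of $E$ that preserves $\Lambda$ preserves $\Lambda'$.

The matrix $h=y^{-1}c$ lies in $\GL_e(D(s))$, and $h^{-1}\gamma_1h=c^{-1}\gamma_1c\in M_e(R)$. Reduce modulo $\eps^N$, put $s=z^{em}$, and let $m\to\infty$. We find that $\gamma_1$ on $\Lambda'/\eps^N$ is a $v$-adic limit of conjugates of $\gamma_1$ on $\Lambda/\eps^N$. In the linear case we can choose $c$ so that $\det h$ is a power of $s$ modulo $\eps$. The determinants of the conjugating matrices are then $e$-th powers, so we may rescale these matrices into $\SL_e(F_v)$. Thus modifications preserve property (1).

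\emph{Idempotents.} Let $\Pi$ be a primitive idempotent of $E$. Take $y(s)=s\Pi+(1-\Pi)$ in the linear case. In the symplectic case, if $\Pi^*\neq\Pi$, take $y(s)=s\Pi+s^{-1}\Pi^*+(1-\Pi-\Pi^*)$. For $a\in D^\times$, the automorphism $s\mapsto as$ of $R$ is trivial modulo $s$ and multiplies $y$ by $y(a)$. So all $y(a)$ preserve $\Lambda'$, and hence so does $\Pi$. We may therefore assume that these idempotents preserve $\Lambda$.

\emph{The radical.} Let $\mathfrak{r}$ be the radical of $O_E$. Let $\mathfrak{t}$ be $O_E$, respectively its skew part. If $\mathfrak{t}\cap\mathfrak{r}$ does not preserve $\Lambda$, choose $a\in\mathfrak{t}\cap\mathfrak{r}^m$ not preserving $\Lambda$, with $m$ maximal. Take $y=\mathsf{c}(a/s)$, where $\mathsf{c}(w)=(1+w)/(1-w)$. The automorphism $s\mapsto s/(1+s)$ of $R$ is trivial modulo $s$ and takes $y$ to
\[ \mathsf{c}(a+a/s)=\mathsf{c}(a)\,y\,\mathsf{c}(w),\qquad w\in(\mathfrak{t}\cap\mathfrak{r}^{3m})\otimes D(s). \]
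By maximality of $m$, $\mathsf{c}(w)$ preserves $\Lambda\otimes D(s)$. So $\mathsf{c}(a)$ preserves $\Lambda'$, and so does $a=(\mathsf{c}(a)-1)/(\mathsf{c}(a)+1)$. The order in $O_E$ preserving the lattice has grown. After finitely many steps $\mathfrak{t}\Lambda\subset\Lambda$. This settles the linear case.

\emph{The symplectic case.} The factors of $E$ interchanged by $*$ split off from $\Lambda$, and their maximal orders preserve it. So assume that every factor $E_i$ is $*$-stable. Identify $\Lambda[1/\eps]$ with $E$. The form is $\sum_i\tr(\alpha_iw_iw_i'^*)$ with $\alpha_i^*=-\alpha_i$. For $w\in\Lambda$ and $a\in O_{E_i}$, the trace of $a\alpha_iw_iw_i^*$ is integral if $a$ is skew and zero if $a$ is symmetric. Hence $\alpha_iw_iw_i^*$ lies in the inverse different of $E_i$. This condition on $w_i$ defines a fractional ideal $\Lambda_i$ on which the form is integral. So $\Lambda\subset\bigoplus\Lambda_i$, and equality holds because $\Lambda$ is self-dual.
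\end{proof}

\subsection{Spherical vectors along a degeneration}
We return to the terminal datum and the function $\phi$ of Proposition \ref{mackey}. Choose $F'$ which splits $S$ and contains $\sqrt{-1}$. Then
\[ F'^n=\bigoplus_j\Sigma_j\otimes M_j,\qquad S_{F'}=\prod_j\End(\Sigma_j),\qquad X=\bigoplus_j1\otimes X_j. \]
In type $C$ the involution permutes the indices. If $j^*=j$, the form on $\Sigma_j\otimes M_j$ is the tensor product of a symmetric and an alternating form.

Fix $j$ and a place $v$ with $F'\subset F_v$. To an automorphism $h_1$ of $M_{j,v}$ we attach $h\in H^{\mathrm{sc}}(F_v)$ as follows. On the summands not mentioned, $h$ is the identity.
\begin{enumerate}
\item[(a)] In type $A$, or if $j^*\neq j$, take $h_1\in\SL(M_{j,v})$. Let $h$ be $1\otimes h_1$ on the $j$-th summand and, in type $C$, the inverse adjoint on the $j^*$-th.
\item[(b)] If $j^*=j$ and $M_j$ is symplectic, take $h_1\in\Sp(M_{j,v})$ and $h=1\otimes h_1$.
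\item[(c)] If $j^*=j$ and $M_j$ is orthogonal, write $\Sigma_j=\Sigma^+\oplus\Sigma^-$ as a sum of Lagrangians. Take $h_1\in\SL(M_{j,v})$. Let $h$ be $1\otimes h_1$ on $\Sigma^+\otimes M_j$ and $1\otimes h_1^{*-1}$ on $\Sigma^-\otimes M_j$.
\end{enumerate}

\begin{prop}\label{nonvanish}
For almost all such $v$, if $h_1^{-1}X_jh_1$ has entries in $\cO_v$, then $V_B^{B_h}\neq0$.
\end{prop}
\begin{proof}
Put $A_h=A_v\cap hM_n(\cO_v)h^{-1}$, $J_h=J_v\cap A_h$ and $U_h=U_J(F_v)\cap(1+J_h)$. Let $\mathbb{L}_h$ be the image of $U_h$ in $\mathbb{V}=(J_v/I_v)^-$, and write $\mathbb{L}$ for this lattice when $h=1$. Discarding finitely many $v$, we may assume the following.
\begin{itemize}
\item $X$ and the above decompositions and forms are defined over $\cO_v$, the forms are unimodular, and $\delta_{0,v}$ is a unit.
\item $\mathbb{L}$ is self-dual for $\psi\circ\beta$.
\item $K_v$ fixes $\phi$ and contains $x_v$. So the restriction $w\in V_B$ of $\phi$ is nonzero and fixed by $B_1$.
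\end{itemize}
Put $S_\cO=S_v\cap M_n(\cO_v)$. The hypothesis on $h_1$ gives
\begin{equation}\label{int}
\tr(XJ_h)\subset\cO_v.
\end{equation}
For $u\in U_J(F_v)$, the operator $\rho(u)=\psi(-\tr(X\log u))\,u$ on $V_B$ depends only on the image of $u$ in $\mathbb{V}$. It satisfies the Heisenberg relation $\rho(a)\rho(b)=\psi(\frac12\beta(a,b))\rho(a+b)$. By \eqref{int}, $U_h$ acts through $\rho$.

\emph{Step 1: $h$ commutes with $S$ and satisfies \eqref{int}.} This covers (a) and (b). The image of $A_h$ in $\bS_v$ is a compact ring containing the maximal order $\bS_\cO$. So $A_h=S_\cO+J_h$. For $b\in B_h$, a lift of $\pi(b)$ can therefore be written as $su$ with $s\in S_\cO^\times$ and $u\in U_h$. In type $C$ one first corrects $s$ by a unipotent square root so that it is a similitude. The element $bu^{-1}\in hK_vh^{-1}$ commutes with $h$, so it lies in $K_v$. It thus fixes $w$ and normalizes $U_h$. It follows that
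\[ w'=\int_{U_h}uw\,du=\int_{\mathbb{L}_h}\rho(a)w\,da \]
is fixed by $B_h$. For $a\notin\mathbb{L}$, the lattice $\mathbb{L}$ acts on $\rho(a)w$ by a nontrivial character. So the projection of $w'$ to the $\mathbb{L}$-invariants is a positive multiple of $w$, and $w'\neq0$.

In case (c), write the $j$-th diagonal block of $A_v$ as $\End(\Sigma_{j,v})\otimes\Delta$. Here $\Delta\subset\End(M_{j,v})$ is a $*$-stable local algebra with residue field $\bF_v$. Let $\Gamma$ be the image of the standard lattice under $h_1$, and let $\Gamma^\vee$ be its dual. Both are stable under $X_j$. Since $\det h_1=1$, an element of $\Delta$ mapping one of these lattices into the other has integral residue. It maps it onto the other exactly when the residue is a unit.

\emph{Step 2: case (c), when $d\Gamma^\vee=\Gamma$ for some $d\in\Delta$.} Then also $d^*\Gamma^\vee=\Gamma$. Replacing $d$ by a unit multiple of $d+d^*$, we may assume $d=c^2$ with $c=c^*$ unipotent. The lattice $c^{-1}\Gamma=c\Gamma^\vee$ is self-dual. It has the same discriminant as the standard lattice, so it is the image of that lattice under an isometry $h_1'$. Put $h'=1\otimes h_1'$, and let $u\in U_J(F_v)$ act as $1\otimes c^{\pm1}$ on $\Sigma^\pm\otimes M_j$.

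Then $h\cO_v^n=uh'\cO_v^n$, so $B_h$ is conjugate to $B_{h'}$ in $B(F_v)$. Both $u^{-1}Xu$ and $uXu^{-1}$ preserve $h'\cO_v^n$, and their mean is congruent to $X$ modulo $J_v^\perp$. So $h'$ satisfies \eqref{int}, and Step 1 applies.

\emph{Step 3: case (c), when there is no such $d$.} Grade $A_v$ using the projection onto $\Sigma^+\otimes M_j$, and let $\lambda$ be the corresponding cocharacter. The components of $A_h$ of nonzero degree now lie in its Jacobson radical. Gauss decomposition gives $B_h=B_h^+B_h^0B_h^-$.

We claim that $w$ has nonzero image in the coinvariants of $V_B$ under $B^+=U_{A_{v,>0}}$. The group $\Sp(\Sigma_{j,v})$ acts through its reduction $\Sp(\overline\Sigma_{j,v})$. Indeed, the kernel lies in $U_I(F_v)$, and $\psi_X$ is trivial on it because $\mathfrak{sp}(\Sigma_j)$ consists of traceless matrices. This action normalizes $\rho$. By the Stone--von Neumann theorem \cite[Ch.~2]{MVW}, $V_B=\omega\otimes\sigma$. Here $\omega$ is the Weil representation attached to $\mathbb{V}$, and $\sigma$ is a smooth representation of $\Sp(\overline\Sigma_{j,v})$ or of its metaplectic cover. Also $w=w_0\otimes w_1$, where $w_0$ spans $\omega^{\mathbb{L}}$ and $w_1$ is spherical.

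In the Schr\"odinger model one sees that $w_0$ survives in the $\mathbb{V}_{>0}$-coinvariants of $\omega$, and that the Siegel unipotent radical acts trivially on them. A nonzero spherical vector survives in the Jacquet module of $\sigma$: by exactness one reduces to an irreducible spherical representation, and this embeds in a principal series (see \cite{Ca}, and \cite{Mc} for covers). The claim follows.

Apply the argument of Step 1 to the degree zero part of $A_v$, acting on these coinvariants. It shows that the average of $w$ over $U_h^0$ is fixed by $B_h^0$ and still has nonzero image. Its translate $w''$ by a suitable power of $\lambda(z)$ is also fixed by $B_h^-$. The average of $w''$ over $B_h$ equals its average over $B_h^+$. This has the same image as $w''$ in the coinvariants, so it is nonzero.
\end{proof}

\subsection{The structure of the orbit}

\begin{thm}\label{structure}
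There are a product $E=\prod E_i$ of finite field extensions of $L$, a module $\Lambda=\bigoplus\Lambda_i$ with $\Lambda_i=O_{E_i}^{r_i}$, an identification $\Lambda/\eps^N=F^n$, and $\gamma\in O_E$ lifting $X$, with the following properties.
\begin{enumerate}
\item $\End_{O_E}(\Lambda)$ maps into $A$, its image contains $S$, and $\bS=\prod M_{r_i}(Z_i)$, where $Z_i$ is the residue field of $E_i$.
\item If $\sigma\neq\sigma'$ are $L$-homomorphisms from $E$ to an algebraic closure of $L$, then $\val(\sigma\gamma-\sigma'\gamma)<N-1$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{inter}(1), an endomorphism of $M_{j,v}$ commuting with $X_j$ gives an element of $A_v$. This element commutes with $S$, so it is a scalar on the $j$-th summand plus an element of $J_v$. Hence $X_j$ is indecomposable over $F_v$.

Apply Lemma \ref{degen} to $X_j$, in its symplectic form in case (b) and in its linear form otherwise. Choose $v$ as in Proposition \ref{nonvanish} such that $Y_1$ is integral and $V^{K_v}$ is finite-dimensional. Take a sequence of elements $h_1$ with $h_1^{-1}X_jh_1\to Y_1$. Its terms are eventually integral. By Proposition \ref{nonvanish} and \eqref{ind}, the corresponding $h$ lie in a compact set modulo $B(F_v)$. The $A_v^\times$-orbit of $X$ is closed by Lemma \ref{slice}. So $\lim h^{-1}Xh$ is conjugate to $X$.

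By the Krull--Schmidt theorem, $Y_1$ is conjugate to $X_j$ or to $-X_j^t$. Thus $Y_1$ is indecomposable, and the algebra in Lemma \ref{degen}(2) has a single factor. A uniformizer of it, or its transpose, gives a nilpotent endomorphism of $M_{j,v}$ which commutes with $X_j$ and whose determinant generates $\eps F_v$.

Consider the $F$-module of $t\in J$ commuting with $S$ and $X$. Over $F'$ we can write $t=\bigoplus1\otimes t_j$. The class of $\eps^{-1}\det t_j$ modulo $\eps$ is a polynomial in the coordinates of $t$ with respect to a set of generators. We have just seen that it is nonzero for each $j$. Since $\bF$ is infinite, for some rational $t$ all the $t_j$ have Eisenstein characteristic polynomials.

Let $O$ be the algebra generated by this $t$ and the center of $S$. After extension to $F'$ one checks that $F^n$ is projective over $O$, that $\End_O(F^n)=S\cdot O$, and that $O$ is the commutant of $S$ and $t$. In particular $X\in O$. Lifting the center of $S$ and the Eisenstein polynomials gives $O_E$ with $O_E/\eps^N=O$, and then $\Lambda$ and $\gamma$. This proves (1).

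For (2), replace each $\sigma\gamma$ by the mean of the $\sigma'\gamma$ with $\val(\sigma\gamma-\sigma'\gamma)\geq N-1$. This operation is Galois equivariant, so it defines $\gamma'\in\gamma+\eps^{N-1}O_E$. Put $E'=L[\gamma']$. Since $\eps^{N-1}A\subset J^\perp$, the reduction of $\gamma'$ lies in $\cX_F$. By Lemma \ref{inter}(1), $\End_{O_{E'}}(\Lambda)$ maps into $A$. Its largest semisimple quotient is therefore $\bS$, as for $\End_{O_E}(\Lambda)$.

Compare dimensions after an unramified base change that makes all factors of $E$ totally ramified. We get $\sum r_i^2=\sum r_m'^2$, where $r'_m=\sum r_i[E_i:E'_m]$, summed over the $E_i$ above the factor $E'_m$ of $E'$. This forces $E'=E$, which is (2).
\end{proof}

\section{Support bounds}\label{bounds}

We keep the notation of Proposition \ref{higgs} and Theorem \ref{structure}. Let $t_i$ be a uniformizer of $E_i$. By Theorem \ref{structure}(1), every $A$-submodule of $\bF^n$ has the form $\bigoplus t_i^{a_i}\Lambda_i/\eps\Lambda$. A simple subquotient is therefore some $t_i^a\Lambda_i/t_i^{a+1}\Lambda_i$. We call the corresponding subquotient bundle of $\bE$ a \emph{layer of type $i$}. Dividing by $t_i^a$, we identify its generic fiber with the simple $\bS$-module $Z_i^{r_i}$.

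Translating the lattices $\cE_v$ by elements of $1+J_v$ does not change the layers.

\subsection{A local normal form}
Put $\Lambda_v=\Lambda\otimes\tilde F_v$, and lift $\delta_v$ to $\tilde F_v^\times$.

\begin{lem}\label{normal}
Let $(\xi_v)$ be adapted. After translation by an element of $1+J_v$, the lattice $\cE_v$ lifts to the $\tilde\cO_v$-span $\tilde\cE_v$ of a basis of $\Lambda_v$ which is stable under $\delta_v\tilde Y_v$. Here
\[ \tilde Y_v=\gamma+\eps^{N-1}\tilde\xi_v, \]
and $\tilde\xi_v\in\End_{O_E}(\Lambda_v)$ is a lift of $\xi_v$.
\end{lem}
\begin{proof}
Give $t_i^a\Lambda_{i,v}$ the valuation $a\val(t_i)$, and take the minimum over $i$. Elements of $\End(\Lambda_v)$ then have operator valuation greater than $-1$. After a first translation, lift $\cE_v$ and the matrix of $\delta_v(X+\eps^{N-1}\xi_v)$. We get a lattice stable under $\delta_v(\gamma+T)$, where $T$ is $\eps^{N-1}$ times a lift of $\xi_v$, plus terms of valuation greater than $N-1$.

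The $E_i$ have degree less than $p$, so they are tame. Over a splitting field the eigenspaces of $\gamma$ are therefore orthogonal for the valuation. By Theorem \ref{structure}(2), $T=T_0+[\gamma,y]$, where $T_0$ commutes with $E$ and
\[ \val y\geq\val[\gamma,y]-(N-1)+c \]
for a fixed $c>0$. Conjugation by $1+y$ replaces $[\gamma,y]$ by a term whose valuation is larger by at least $c$. Iterating, we obtain $u$ with $\val(u-1)>0$ which conjugates $\gamma+T$ to an operator $\tilde Y_v$ of the required form.

Both operators reduce into $\cX_{F_v}$, so $u$ reduces into $A_v$ by Lemma \ref{inter}(1). It acts trivially on all simple subquotients, so it reduces into $1+J_v$.
\end{proof}

\subsection{Approximate roots}
Let $P$ be a monic polynomial of degree $ml\leq n$. Its \emph{approximate root} of degree $m$ is the unique monic $Q$ with $\deg(P-Q^l)<ml-m$. The coefficients of $Q$ are universal polynomials over $\mathbb{Z}[1/l]$ in those of $P$. The next lemma is a version of a result of \cite{AM}. We work in an algebraic closure of $L_v$.

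\begin{lem}\label{approx}
Let $D_1,\dots,D_m$ be disjoint closed discs of radius $\varrho$, such that $\prod_{j\neq i}\operatorname{dist}(D_i,D_j)$ is independent of $i$. Suppose that $P$ has $l$ roots in each disc. Then $Q$ has one root in each $D_i$, at distance less than $\varrho$ from the mean of the roots of $P$ in $D_i$.
\end{lem}
\begin{proof}
Let $\|\cdot\|$ be the supremum norm on $\bigcup D_i$. Start with any monic $Q$ of degree $m$ having one root $q_i$ in each disc. It has the same norm on every disc, and $\|P\|=\|Q\|^l$. For $a\neq0$ of degree less than $m$, Lagrange interpolation gives $\|a\|=\max|a(q_i)|$, and $|a-a(q_i)|<\|a\|$ on $D_i$. So passing to the remainder modulo $Q$ does not increase norms. The expansion $P=Q^l+a_1Q^{l-1}+\dots+a_l$, with $\deg a_j<m$, therefore has $\|a_j\|\leq\|Q\|^j$.

Hence $Q+a_1/l$ again has one root in each disc. Replacing $Q$ by it lowers $\deg a_1$. We finally reach $a_1=0$, and $Q$ is then the approximate root. In a coordinate $T$ on $D_i$ centered at $q_i$, the reduction of $P$ is proportional to $T^l+c_2T^{l-2}+\dots+c_l$ with constants $c_j$. Its roots have mean zero.
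\end{proof}

\subsection{Poles of spectral projectors}
This subsection is needed only in type $C$, where $E$ may have several factors. Assume $\kappa\geq0$. Constants implied by $O(\cdot)$ depend only on $n$ and $N$.

Adjoin to $\tilde\cO_v$ enough roots of unity of order prime to $p$, together with $\tau=\eps_v^{1/n!}$ and $z^{1/n!}$. Call the resulting regular ring $\cO'$, and let $L'$ be the corresponding extension of $L_v$. By tameness, $L'$ contains all the $\sigma\gamma$. For $y\in L'^\times$, let $o_v(y)$ be the order $\ord_v$ of its $\tau$-adic leading coefficient. Put
\[ \eta_v=\sum|o_v(\delta_v(\sigma\gamma-\sigma'\gamma))|, \]
summed over ordered pairs of distinct eigenvalues of $\gamma$ on $\Lambda$, counted with multiplicity.

Let $\mathcal{R}_c$ be the ring of series $\sum_{j\geq0}a_j(\tau/z^c)^j$ with $a_j\in\cO'$. Call $y$ \emph{moderate} if $y\in\tau^{-b}z^{-c}\mathcal{R}_c$ with $b=O(1)$ and $c=O(\eta_v)$. An element of $\mathcal{R}_c$ of $\tau$-adic order at least $j$ is divisible by $(\tau/z^c)^j$ in $\mathcal{R}_c$. This has two consequences for a moderate $y$ and $j=O(1)$.
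\begin{itemize}
\item If $\val(\tau^{-j}y)\geq0$, then the reduction of $\tau^{-j}y$ has a pole of order $O(\eta_v)$.
\item If $\val(\tau^{-j}y)=0$ and $o_v(y)=O(\eta_v)$, then $y^{-1}$ is moderate, by the geometric series.
\end{itemize}

\begin{lem}\label{poles}
We have $\sum_v\eta_v\deg v=O(\kappa)$. In a basis of $\tilde\cE_v$, the projector $\Pi_i$ onto $\Lambda_{i,v}$ has moderate entries. The characteristic polynomial of $\delta_v\tilde Y_v$ on $\Lambda_{i,v}$ has moderate coefficients.
\end{lem}
\begin{proof}
The characteristic polynomial $P$ of $\delta_v\tilde Y_v$ has coefficients in $\tilde\cO_v$. So does the monic polynomial whose roots are the differences of the roots of $P$. The differences of valuation less than $N-1$ have the same leading terms as the $\delta_v(\sigma\gamma-\sigma'\gamma)$.

Let $\rho_1<\rho_2<\cdots$ be their valuations. Let $s_j(v)$ be the sum of $o_v$ over the differences of valuation $\rho_j$, and let $s_j^-(v)$ be the sum of the negative terms. Elements of $\tilde\cO_v$ have $o_v\geq0$. The Newton polygon for the lexicographic valuation $(\val,o_v)$ therefore gives $s_1+\dots+s_{j-1}+s_j^-\geq0$. Hence
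\[ \eta_v=\sum_j(s_j-2s_j^-)\leq\sum_j\bigl(s_j+2s_1+\dots+2s_{j-1}\bigr). \]
The product of the $\sigma\gamma-\sigma'\gamma$ of valuation $\rho_j$ lies in $L$. Its leading term is a rational section of a power of $\cL$, which has degree zero. So $\sum_vs_j(v)\deg v$ is $\kappa$ times the number of factors. This proves the first assertion.

Call a set of elements $\delta_v\sigma\gamma$ a cluster if it is cut out by a disc. Let $P_{\mathfrak{c}}$ be the factor of $P$ whose roots lie within valuation $N-1$ of a member of the cluster $\mathfrak{c}$. We show that every $P_{\mathfrak{c}}$ is moderate, starting from $P$.

Suppose that $P_{\mathfrak{c}}$ is moderate and that $\mathfrak{c}$ has diameter $|\tau|^j>0$. Translate the variable by the mean of the roots and rescale it by $\tau^jz^{-c'}$. For suitable $c,c'=O(\eta_v)$ we obtain a monic polynomial over $\mathcal{R}_c$. Modulo $\tau/z^c$ it factors according to the maximal proper subclusters of $\mathfrak{c}$. The resultants of the factors have order $O(\eta_v)$. After increasing $c$ by twice their total order, Hensel's lemma lifts the factorization to $\mathcal{R}_c$. So the polynomials of the subclusters are moderate. The induction takes at most $n$ steps.

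In particular, the factor $P'$ of $P$ belonging to $\Lambda_i$ and its cofactor $P''$ are moderate. Their resultant has valuation $O(1)$ and $o_v=O(\eta_v)$, so its inverse is moderate. The product of this resultant with $\Pi_i$ is a universal polynomial in $\delta_v\tilde Y_v$ and the coefficients of $P'$ and $P''$.
\end{proof}

\subsection{Maps between layers}
Below, $\cD$ denotes a line bundle on $\bC$ with a generic trivialization. Let $\xi_v^\circ$ be the $i$-th component of $\xi_v$ minus its scalar part, in $M_{r_i}(Z_i\otimes\bF_v)$.

\begin{prop}\label{symbols}
Assume that $E$ is a field or that $\kappa\geq0$. There is $c\geq0$, with $c=0$ if $E$ is a field and $c=O(\kappa)$ otherwise, such that the following hold for layers of type $i$. Put $d=[E_i:L]$.
\begin{enumerate}
\item For any two layers $\cF,\cF'$, the field $Z_i$ is spanned over $\bF$ by elements that define morphisms $\cF\to\cF'\otimes\cD$ with $\deg\cD=j\kappa+c$ and $0\leq j<d$.
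\item Given a layer $\cF$ and an adapted family $(\xi_v)$, there are a layer $\cF'$, an element $y\in Z_i^\times$, and $\cD$ of degree $d\kappa+c$, such that $y\xi_v^\circ$ maps $\cF_v$ into $(\cF'\otimes\cD)_v$ for every $v$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\rho_1<\dots<\rho_m$ be the valuations of the differences of the $d$ conjugates of the component $\gamma_i\in E_i$, and put $\rho_{m+1}=N-1$. Let $d_j$ be the number of closed discs of radius $|\eps|^{\rho_j}$ that contain a conjugate; call them the discs of level $j$. The Galois group permutes the conjugates transitively. So $1=d_1\mid d_2\mid\dots\mid d_{m+1}=d$, and the discs of each level satisfy the hypothesis of Lemma \ref{approx}. Let $Q_j$ be the approximate root of degree $d_j$ of the characteristic polynomial of $\tilde Y_v$ on $\Lambda_{i,v}$. We write $\gr$ for the graded ring of a valued field.

Let $j\leq m$. The conjugates in a disc of level $j$ are equidistant from their mean, so this distance is the radius. By Lemma \ref{approx}, on the $\sigma$-eigenspace $Q_j(\tilde Y_v)$ has the same leading term as the scalar $\prod_\mu(\sigma\gamma_i-\mu)$. Here $\mu$ runs over the means of the conjugates in the discs of level $j$. So the leading term of $Q_j(\tilde Y_v)$ is multiplication by a nonzero homogeneous element $y_j\in\gr E_i$ which does not depend on $v$.

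As a function of $\sigma$, the element $\sigma y_j$ is constant on each disc of level $j+1$. It separates those that lie in one disc of level $j$. By the Vandermonde determinant, the $d$ monomials
\[ y_1^{a_1}\cdots y_m^{a_m},\qquad 0\leq a_j<d_{j+1}/d_j, \]
form a basis of $\gr E_i$ over $\gr L$. They are the leading terms of the values at $\tilde Y_v$ of the polynomials $\prod Q_j^{a_j}$, which have degree at most $d-1$. In the same way, up to terms of higher valuation, $Q_{m+1}(\tilde Y_v)$ acts on the $\sigma$-eigenspace as
\[ \eps^{N-1}\xi_v^\circ\prod_{\sigma'\neq\sigma}(\sigma\gamma_i-\sigma'\gamma_i). \]

Let $Q$ be one of these products or $Q_{m+1}$, and put $T=\delta_v^{\deg Q}Q(\tilde Y_v)\Pi_i$. If $E$ is a field, $T$ preserves $\tilde\cE_v$, because the approximate roots of the characteristic polynomial of $\delta_v\tilde Y_v$ have coefficients in $\tilde\cO_v$. In general, $T$ has moderate entries by Lemma \ref{poles}.

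Let $\cF$ and $\cF'$ correspond to $t_i^a\Lambda_i$ and $t_i^{a'}\Lambda_i$. Suppose that the leading term found above has valuation $(a'-a)\val(t_i)+l$ with $l\in\mathbb{Z}$. Represent an element of $\cF_v$ by $w\in\tilde\cE_v$. Then $\eps_v^{-l}Tw\in t_i^{a'}\Lambda_{i,v}$. If $E$ is a field, this vector lies in $\tilde\cE_v[1/\eps_v]\cap\Lambda_v=\tilde\cE_v$. In general its reduction has a pole of order $O(\eta_v)$.

So the leading term of $Q(\tilde Y_v)$ maps $\cF_v$ into $(\cF'\otimes\cD)_v$, where $\cD$ is $\cL^l$ twisted by $\deg Q$ times the divisor of $\delta$ and by a fixed effective divisor. That divisor is zero if $E$ is a field, and has multiplicities $O(\eta_v)$ otherwise. Let $c$ be its degree. Both assertions follow.
\end{proof}

\subsection{Type $A$}

\begin{thm}\label{typeA}
In type $A$ we have $\kappa\geq0$ and $\mu_{\max}(\bE)-\mu_{\min}(\bE)\leq(n-1)\kappa$.
\end{thm}
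\begin{proof}
By Proposition \ref{higgs}, $E=E_1$ is a field. Put $d=[E:L]$, $Z=Z_1$ and $\Sigma=Z^{r_1}$, so that $n=dr_1$. The layers are the graded pieces of a filtration of $\bE$. For $Z$-subspaces $W\subset W'\subset\Sigma$, let $\cF[W'/W]$ be the corresponding subquotient bundle of a layer $\cF$.

Let $0\neq W\neq\Sigma$. Apply Proposition \ref{higgs} to an idempotent of $S$ with image $W$ in $\Sigma$, and then Proposition \ref{symbols}(2). We get a nonzero $Z$-linear map $\xi_W:W\to\Sigma/W$ with the following property. For every layer $\cF$, a $Z^\times$-multiple of $\xi_W$ defines a morphism
\begin{equation}\label{xiW}
\cF[W]\to\cF'[\Sigma/W]\otimes\cD,\qquad\deg\cD=d\kappa.
\end{equation}

Suppose $\kappa<0$, so that $g=0$. If $d>1$, the element $y_1$ embeds every layer into a negative twist of a layer, which is impossible. If $d=1$, then $\bE$ is the only layer and is a sum of line bundles. Then \eqref{xiW} is impossible for a summand of largest degree. Hence $\kappa\geq0$.

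Define $0=W_0\subsetneq W_1\subsetneq\dots\subsetneq W_l=\Sigma$ as follows. Let $\mu_j$ be the maximum of $\mu_{\max}(\cF[\Sigma/W_{j-1}])$ over all layers. Let $\mathcal{Z}_j$ be a semistable subbundle attaining it, and let $W_j/W_{j-1}$ be the $Z$-span of its generic fiber. Then $l\leq r_1$ and $\mu_{\max}(\bE)\leq\mu_1$.

By Proposition \ref{symbols}(1), each $\cF[W_j/W_{j-1}]$ is generically spanned by images of bundles $\mathcal{Z}_j\otimes\cD^{-1}$ with $\deg\cD\leq(d-1)\kappa$. So its minimal slope is at least $\mu_j-(d-1)\kappa$.

For $j<l$, let $i\leq j$ be minimal with $\xi_{W_j}(W_i)\neq0$. Then \eqref{xiW} for $W_j$ induces a nonzero map on $\mathcal{Z}_i$, so $\mu_i\leq\mu_{j+1}+d\kappa$. By induction, $\mu_{j+1}\geq\mu_1-jd\kappa$. Therefore
\[ \mu_{\min}(\bE)\geq\mu_1-(r_1-1)d\kappa-(d-1)\kappa=\mu_1-(n-1)\kappa.\qedhere \]
\end{proof}

\subsection{Type $C$}

\begin{thm}\label{typeC}
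In type $C$, if $\kappa\geq0$, then $\mu_{\max}(\bE)-\mu_{\min}(\bE)\leq c(n,N)\kappa$ for a constant $c(n,N)$.
\end{thm}
\begin{proof}
The bundle $\bE$ has a symplectic form with values in a line bundle $\cM$. Subtract $\frac12\deg\cM$ from all slopes. It suffices to show that $\mu_{\max}(\cF)\leq nc_1$ for each layer $\cF$, where $c_1=2n\kappa+2c$ and $c$ is as in Proposition \ref{symbols}.

Let $\cF$ have type $i$ and generic fiber $\Sigma$. The algebra $A$ and the simple factors of $\bS$ are $*$-stable, so $\cF^\vee\otimes\cM$ is also a layer of type $i$. Proposition \ref{symbols} provides the following, always with $\deg\cD\leq c_1$:
\begin{itemize}
\item morphisms $\cF\to\cF\otimes\cD$ spanning $Z_i$;
\item an $\bS$-linear generic isomorphism $\iota:\cF\to\cF^\vee\otimes\cM\otimes\cD$;
\item for each adapted family, an element $y\in Z_i^\times$ with $y\xi_v^\circ\cF_v\subset(\cF\otimes\cD)_v$ for all $v$.
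\end{itemize}
The second item gives $\mu(\cF)\leq c_1/2$.

Suppose $\mu_{\max}(\cF)>nc_1$. Then some gap between consecutive Harder--Narasimhan slopes of $\cF$ exceeds $c_1$. The first such gap gives a subbundle $\cW$ with
\[ \mu_{\min}(\cW)>c_1,\qquad\mu_{\min}(\cW)>\mu_{\max}(\cF/\cW)+c_1. \]
So $\Hom(\cW,(\cF/\cW)\otimes\cD)=0$ for $\deg\cD\leq c_1$, and $\Hom(\cW,\cW^\vee\otimes\cM\otimes\cD)=0$ for $\deg\cD\leq2c_1$. Hence the generic fiber $W$ of $\cW$ is a $Z_i$-subspace which is totally isotropic for $\iota$.

If $e_0\in M_{r_i}(Z_i)$ is an idempotent with image $W$, then $e_0^*e_0=0$. The idempotent $e_0-\frac12e_0e_0^*$ has the same image and lifts to a splitting idempotent. Apply Proposition \ref{higgs} to it. If $l=1$, all the $\xi_v$ induce the same rational map $W\to\Sigma/W$, which is nonzero because $\xi$ is skew. This contradicts the first vanishing. If $l=2$, they induce the same nonzero rational map $W\to\Sigma/W^\perp$. Composing with $\iota$ contradicts the second.
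\end{proof}

\section{Constructions of Hecke-finite functions}\label{examples}

In this section $N=2$, $g\geq2$ and $K=G(\cO)$. Fix a nontrivial character $\bar\psi$ of $\bA/\bF$. If a lattice $\mathfrak{a}\subset\bA$ defines the line bundle $\mathcal{A}$, then the $\alpha\in\bF$ with $\bar\psi(\alpha\mathfrak{a})=1$ form $H^0(\bC,\omega_{\bC}\otimes\mathcal{A}^{-1})$. Write $\cN\cO=\eps\mathfrak{n}$, so that $\mathfrak{n}$ defines $\cL$. Teichm\"uller lifts show that $H^0(C,\cO_C)\to k$ is surjective.

\subsection{Poincar\'e series}\label{poinc}
Let $\lambda$ be a cocharacter of the split maximal torus $T$. It defines a grading $\g=\bigoplus\g_i$ and a parabolic subgroup $P=G_0U_P$. Let $Q$ be the inverse image of $P$ under reduction modulo $\eps$. Then $G(\A)=Q(\A)K$.

We will choose a unipotent subgroup $U\subset Q$ with reduction in $U_P$, a character $\chi$ of $U(\A)$ trivial on $U(F)$, and $q\in Q(\A)$ such that $\chi$ is trivial on $U(\A)\cap qKq^{-1}$. Let $\varphi$ be supported on $U(\A)qK$ and equal to $\chi(u)$ on $uqK$. Put
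\[ f_q(x)=\sum_{\gamma\in U(F)\backslash G(F)}\varphi(\gamma x). \]
We use two facts.
\begin{enumerate}
\item Let $U(F)\subset\Gamma\subset G(F)$, where $\Gamma$ normalizes $(U(\A),\chi)$. Suppose that the $q'\in Q(\A)$ with $\chi$ trivial on $U(\A)\cap q'Kq'^{-1}$ lie in a compact set modulo $\Gamma$. Then $f_q$ is Hecke-finite. Indeed, it lies in the image of the representation of $(U(\A),\chi)$-equivariant functions in $\cS(\Gamma\backslash G(\A))$, whose $K$-invariants are finite-dimensional.
\item Suppose that $q$ reduces to $\lambda(a)$, where $a\bO$ defines a line bundle of positive degree. Then only $\gamma\in Q(F)$ contribute to $f_q(q)$. Indeed, for $u\in U(\A)$ the subspaces $\g_{\geq i}$ give the Harder--Narasimhan filtration of the adjoint bundle of $\bar u\bar q$.
\end{enumerate}

\subsection{The extremal bundle for $\PGL_n$}

\begin{prop}\label{sharp}
For $G=\PGL_n$, the set $r(S_h)$ contains $\omega_{\bC}^{n-1}\oplus\dots\oplus\omega_{\bC}\oplus\cO_{\bC}$.
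\end{prop}
\begin{proof}
Let $\lambda$ be the half sum of the positive coroots, and let $U$ be the inverse image of $U_P$. Let $q\in T(\A)$ lift $\lambda(a)$, where $a\bO$ is the conductor of $\bar\psi$, which defines $\omega_{\bC}$. For $u\in U_P(\A)$ and $Y\in\g(\bA)$ put
\[ \chi((1+\eps Y)u)=\bar\psi\Bigl(\alpha Y_{n1}+\sum_i\bar u_{i,i+1}\Bigr), \]
where $\alpha$ corresponds to a nonzero section of $\omega_{\bC}^n\otimes\cL^{-1}$. Then $\chi$ is trivial on $U(\A)\cap qKq^{-1}$.

For $q'=\operatorname{diag}(b_1,\dots,b_n)$, the same condition bounds from below the divisors of $b_1/b_2,\dots,b_{n-1}/b_n$ and $b_n/b_1$. Their sum is zero, so there are finitely many possibilities. By fact (1) with $\Gamma=U(F)$, the function $f_q$ is Hecke-finite.

By fact (2), the cosets contributing to $f_q(q)$ are indexed by $T(\bF)\cap T(\bO)=T(k)$. They have representatives in $T(H^0(C,\cO_C))\subset K$, and these commute with $q$. So $f_q(q)=|T(k)|\neq0$.
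\end{proof}

\subsection{The remaining types}

\begin{prop}\label{other}
Suppose that $p>\dim G$ and that some simple factor of $G$ is not of type $A$ or $C$. Then $r(S_h)$ meets infinitely many Harder--Narasimhan strata.
\end{prop}
\begin{proof}
\emph{Step 1: a twisted Levi subgroup.} The Dynkin diagram contains a subdiagram of type $G_2$, $B_3$ or $D_4$. Let $\Psi$ be its root system and let $\theta\in\Psi$ be a long root. Take $\lambda=\theta^\vee$, so that $\g=\bigoplus_{|i|\leq2}\g_i$ with $\g_2=\g_\theta$. As a module over the group $\SL_2$ attached to $\theta$, the space $\g_{\mathrm{odd}}=\g_1\oplus\g_{-1}$ is $k^2\otimes\g_1$. Let $\vartheta$ be conjugation by $\theta^\vee(-1)$.

Some element $w$ of the Weyl group preserves $\Psi$ and fixes no nonzero vector orthogonal to $\Psi$. On the factor containing $\Psi$, take $-1$ if it lies in the Weyl group. For $D_m$ with $m$ odd, take $\Psi$ on the first four coordinates and change the signs of the coordinates $4,\dots,m$. For $E_6$, take an element inducing triality on $D_4$. On the other factors take Coxeter elements. Multiplying by an element of $W(\Psi)$, we may assume that $w\theta=\theta$.

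Twist the torus $(\bigcap_{\alpha\in\Psi}\ker\alpha)^\circ$ by $w$ inside $G_0$. We obtain an anisotropic $k$-torus $Z\subset G_0$ commuting with $\SL_2$. Let $M$ be its centralizer, with Lie algebra $\fm$. On $[\fm,\fm]$ the fixed algebra of $\vartheta$ has dimension $6$, $9$ or $12$, which is $|\Psi|/2$. So $\vartheta$ is the split involution of $[\fm,\fm]$. Hence $\fm_{\mathrm{odd}}$ contains regular semisimple elements of $\fm$, and these have closed $M^{\vartheta}$-orbits and stabilizers finite modulo $Z$ \cite{Le}. Since $p>\dim G$, we can choose such an element $\zeta^0=\zeta^0_1+\zeta^0_{-1}$ over $k$. We can also choose $s_0\in\operatorname{Lie}Z(k)$ with centralizer $M$.

\emph{Step 2: the character.} Put
\[ Q^+=(1+\eps\g_{\geq-1})U_P,\qquad Q^{++}=(1+\eps\g_{\geq0})U_\theta. \]
These are normal in $Q$. The quotient $Q/Q^+$ is the $\bF$-group $Q_0=G_0U_{-\theta}$, where $U_{-\theta}$ comes from $1+\eps\g_{-2}$. We write $[q]$ for the image of $q$ in $Q_0$. The group $Q_0$ acts on $Q^+/Q^{++}=\g_{\mathrm{odd}}$ by the adjoint action. Let $U\subset Q^+$ be the inverse image of $\fm_{\mathrm{odd}}$.

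Since $g\geq2$, there are $\alpha,\alpha'\in\bF^\times$ with $\bar\psi(\alpha\bO)=\bar\psi(\alpha'\mathfrak{n})=1$. For $b\in\SL_2(\bF)$ put
\[ s=\alpha's_0,\qquad\zeta=\Ad(b)(\alpha'\zeta^0_1+\alpha\zeta^0_{-1}). \]
Over the algebraic closure, $\zeta$ is $\SL_2$-conjugate to a nonzero multiple of $\zeta^0$. Using the Killing form, define
\[ \chi((1+\eps Y)u)=\bar\psi\bigl(\langle s,Y_0\rangle+\langle\zeta,u_1+Y_{-1}\rangle\bigr), \]
where $u\in U_P(\A)$ has image $u_1\in\g_1(\bA)$. We have $\langle s,[\fm,\g]\rangle=0$. It follows that $\chi$ is a character of $U(\A)$ and is invariant under $Q^+(\A)$. It also follows that elements $q$ with $[q]\in M$ normalize $U$, and act on $\chi$ through the action of $[q]$ on $\zeta$.

We check the hypothesis of fact (1), with $\Gamma$ the inverse image of $Z(\bF)$ in $Q(F)$. Recall that if $H_1\subset H_2$ are smooth connected linear groups and $H_2/H_1$ is finite over an affine space, then the inverse image in $H_2(\bA)$ of a compact adelic set is compact modulo $H_1(\bA)$.

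Suppose that $\chi$ is trivial on $U(\A)\cap q'Kq'^{-1}$, and let $l$ be the $G_0$-component of $[q']$. Restricting to $Q^{++}$ shows that $\Ad(l^{-1})s$ lies in a fixed compact set. The $G_0$-orbit of $s$ is closed. So, up to right translation by a fixed compact set, $[q']\in(Q_0\cap M)(\bA)$. Then $\Ad([q']^{-1})\zeta$ lies in a fixed compact set. By Step 1, the orbit map $(Q_0\cap M)/Z\to\fm_{\mathrm{odd}}$ is finite. So $[q']$ lies in a compact set modulo $Z(\bA)$. Finally, $Z(\bF)\backslash Z(\bA)$ and $Q^+(F)\backslash Q^+(\A)$ are compact.

\emph{Step 3: the point $q$.} The image of $Q^+(\A)\cap K$ in $\g_{\mathrm{odd}}(\bA)$ is $(\bO\oplus\mathfrak{n})\otimes\g_1$. By the Iwasawa decomposition in $\SL_2(\bA)$, we can write $b=[q]c$. Here $c$ stabilizes $\bO\oplus\mathfrak{n}$, and $q=(1+\eps Y)\theta^\vee(a)$ with $Y\in\g_{-2}(\bA)$. By the choice of $\alpha$ and $\alpha'$, the character $\chi$ is trivial on $U(\A)\cap qKq^{-1}$. So $f_q$ is defined and Hecke-finite.

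The lattice $[q](\bO\oplus\mathfrak{n})=b(\bO\oplus\mathfrak{n})$ defines a bundle isomorphic to $\cO_{\bC}\oplus\cL$. The second coordinate axis defines a line subbundle $\ell$ of it, and $a\bO$ defines a line bundle of degree $-\deg\ell$. As $b$ varies, $\ell$ runs through all line subbundles of $\cO_{\bC}\oplus\cL$. So $-\deg\ell$ is unbounded. It remains to show that $f_q(q)\neq0$ when $\deg\ell<0$.

\emph{Step 4: nonvanishing.} Let $\gamma=uy$ with $\gamma\in G(F)$, $u\in U(\A)$ and $y\in qKq^{-1}$. We show that $\chi(u)=1$. Then $f_q(q)$ is a positive integer.

By fact (2), $\gamma\in Q(F)$. The element $[\gamma]$ normalizes $\SL_2$ and induces an automorphism of $\mathbb{P}(\cO_{\bC}\oplus\cL)$ preserving $\ell$. Lift it to an automorphism of $\cO_{\bC}\oplus\cL$ which is the identity on $\ell$. Its difference from the identity factors through a line bundle of positive degree, so it vanishes. Hence $[\gamma]$ lies in $G_0(k)$ and acts trivially on $\g_{-2}$. A lift of $[\gamma]$ to $G_0(H^0(C,\cO_C))$ lies in $K$ and commutes with $q$. Dividing $\gamma$ and $y$ by it, we may assume that both lie in $Q^+$.

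Write $\g_{\mathrm{odd}}=\fm_{\mathrm{odd}}\oplus\fm_{\mathrm{odd}}^\perp$. This decomposition is defined over $k$ and is $\SL_2$-stable. The images of $\gamma$ and $y$ have the same component $\xi$ in $\fm_{\mathrm{odd}}^\perp$. Lift $\xi/2$ to $\gamma_1\in Q^+(F)$ and to $y_1\in Q^+(\A)\cap qKq^{-1}$. Both groups are $\vartheta$-stable. Put $\gamma_2=\gamma_1\vartheta(\gamma_1)^{-1}$ and $y_2=y_1\vartheta(y_1)^{-1}$. These are lifts of $\xi$ which $\vartheta$ inverts.

They differ by an element of $Q^{++}(\A)$. On that group $\chi$ is invariant under $\vartheta$ and under $Q^+(\A)$. So $\chi(\gamma_2y_2^{-1})^2=1$, and $\chi(\gamma_2y_2^{-1})=1$ because $p$ is odd. Now
\[ u=(\gamma\gamma_2^{-1})(\gamma_2y_2^{-1})(y_2y^{-1}). \]
The first factor lies in $U(F)$ and the last in $U(\A)\cap qKq^{-1}$. Hence $\chi(u)=1$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Part (1) is Proposition \ref{CT}(a).

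For (2), fix a principal congruence subgroup $K$ with $\kappa\geq0$. Let $f$ be weakly Hecke-finite and $K$-invariant, with $f(x)\neq0$. Apply Theorem \ref{typeA} or Theorem \ref{typeC} to each simple factor of $G^{\mathrm{ad}}$. The Harder--Narasimhan coweight of the reduction of $x$ then lies in a finite set that does not depend on $f$. Each stratum has finitely many $k$-points, and the map $G(F)\backslash G(\A)/K\to\Bun_G(\bC)$ has finite fibers. So all such $f$ are supported on one finite set. The representation of weakly Hecke-finite functions is therefore admissible. It contains every Hecke-finite function, and (2) follows.

The inclusion in (3) is Theorem \ref{typeA} with $\kappa=2g-2$, applied to each simple factor.

For the lower bounds, let $C_2\subset C$ be the subscheme defined by $\cN^2$. Pullback from $C_2$ to $C$ preserves compact support, Hecke-finiteness of unramified functions, and the image of the support under $r$. So Proposition \ref{sharp} gives $b_h(C,\PGL_n)\geq n-1$, which completes (3). Likewise Proposition \ref{other} gives $b_h(C,G)=\infty$ in the situation of (4). Each unramified function has finite support, so the space of Hecke-finite ones is then infinite-dimensional. \qed

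\end{document}
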